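\documentclass[a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\Ww}{\mathcal{W}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Gv}{\check{G}}
\newcommand{\M}{\mathrm{M}}
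\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Higgs}{\mathrm{Higgs}}
\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}

\title{Local systems on the complement of the wobbly divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let $X$ be a smooth projective complex curve of genus $g \geq 2$ and let $G$ be a simple adjoint group, with
$(g,G) \neq (2,\PGL_2)$. We show that the character variety of $X$ for the Langlands dual group is the normalization of an
irreducible component of a character variety of the locus of very stable $G$-bundles. The latter variety is defined by
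bounding the rank of $T-1$ for the monodromy $T$ around each wobbly divisor. For $g \geq 5$ no local condition is needed:
up to a twist of rank one, every small deformation of the local system of a general Hecke eigensheaf comes again from a Hecke
eigensheaf. This last statement also holds on the moduli spaces of vector bundles with fixed determinant.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective complex curve of genus $g \geq 2$ with canonical bundle $K$. Let $G$ be a simple group of
adjoint type, with Lie algebra $\fg$ and Langlands dual group $\Gv$. We assume throughout that $(g,G) \neq (2,\PGL_2)$.
We fix a connected component $\Mm$ of the stack $\Bun_G$ of $G$-bundles on $X$. Its dimension is $N = (g-1)\dim G$.
A bundle $E$ is \emph{very stable} if zero is the only nilpotent element of $H^0(X,\fg_E \otimes K)$, and \emph{wobbly}
otherwise. The very stable bundles form a dense open substack \cite{L}, \cite{Fa}
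$$ j : \Uu = \Mm \setminus \Ww \hookrightarrow \Mm . $$
Drinfeld claimed that $\Ww$ is a divisor. Pal and Pauly \cite{PP} proved this in rank two and found the components and their
classes. For higher rank see \cite{P}, and for arbitrary groups see \cite{FK}.

\bigskip

This paper is about the (orbifold) fundamental group $\Gamma = \pi_1(\Uu)$. Its abelian counterpart is the fundamental group
of the Jacobian, and geometric class field theory says that this group has the same characters as $\pi_1(X)$. For simple $G$,
consider the character variety
$$ \Xx = \Hom(\pi_1(X),\Gv)/\!/\Gv, \qquad \dim \Xx = 2N, $$
and its open subset $\Xx^\circ$ of irreducible representations whose centralizer is the center of $\Gv$. The geometric
Langlands correspondence \cite{GR1}, \cite{GR5} attaches to $\sigma \in \Xx^\circ$ a Hecke eigensheaf. Its restriction to
$\Uu$ is an irreducible local system $V_\sigma$ of rank
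$$ R = \prod_k d_k^{(2d_k-1)(g-1)}, $$
where the $d_k$ are the degrees of the basic invariants of $\fg$.

Much of the interest in wobbly divisors comes from the program of Donagi and Pantev \cite{DP1}, \cite{DP2}, \cite{DPS}, which
aims to construct $V_\sigma$ directly on $\Uu$ and then to verify the Hecke property. This raises the question of how the
$V_\sigma$ sit among all representations of $\Gamma$. Little is known about this group. Bhattacharya and Matsubara \cite{BM}
gave a presentation for intersections of two quadrics, which covers rank two and fixed odd determinant in genus two. To our
knowledge, the deformations of $V_\sigma$ as a local system on $\Uu$ had not been determined in any of the cases considered here.

\bigskip

Our first result is a non-abelian form of the statement about the Jacobian. Let $W_1,\ldots,W_s$ be the irreducible
components of $\Ww$ and let $\gamma_i \in \Gamma$ be a meridian around $W_i$. The conormal variety of $W_i$ is a component of
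the global nilpotent cone, and we denote its multiplicity by $m_i$. Put
$$ \Ch(\Gamma) = \Hom(\Gamma,\GL_R)/\!/\GL_R , $$
and let $\Ch^m(\Gamma) \subset \Ch(\Gamma)$ be the closed subscheme given by the determinantal conditions
$\rk(\rho(\gamma_i)-1) \leq m_i$ for $1 \leq i \leq s$.

\begin{theorem} \label{thm1}
The map $\sigma \mapsto V_\sigma$ extends to a finite morphism
$$ \Phi : \Xx \longrightarrow \Ch^m(\Gamma). $$
Its image is a generically reduced irreducible component of $\Ch^m(\Gamma)$, and $\Phi$ is the normalization of this component.
\end{theorem}

Thus the character variety of the curve can be found inside the representation theory of $\Gamma$, and near a general
$V_\sigma$ the Hecke property follows from $s$ rank conditions. The correspondence itself only controls deformations of the
eigensheaf on the whole stack. A deformation of $V_\sigma$ could fail to extend across the singular locus of $\Ww$, whose
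structure is unknown. We exclude this by a depth estimate for the $\Dd$-modules of Beilinson and Drinfeld \cite{BD}.

\bigskip

Our second result removes the local conditions. Let $\TT$ be the identity component of $\Hom(\Gamma,\CC^*)$.

\begin{theorem} \label{thm2}
Assume $g \geq 5$. Then $\dim \TT = s-1$, the morphism
$$ \Xx \times \TT \longrightarrow \Ch(\Gamma), \qquad (\sigma,t) \mapsto \Phi(\sigma) \otimes t $$
is finite, and its image is a generically reduced irreducible component of $\Ch(\Gamma)$. For general $\sigma$ the differential
of $\Phi$ induces an isomorphism
$$ H^1(X,\check{\fg}_\sigma) \cong H^1(\Gamma,\End_0 V_\sigma), $$
where $\End_0$ denotes traceless endomorphisms.
\end{theorem}

Here the proof compares $H^1(\Gamma,\End V_\sigma)$ with the first cohomology of the part of a general Hitchin fiber lying over
$\Uu$. The comparison is suggested by the proposal of \cite{DP1} that a Hitchin fiber should be the spectral cover of
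$V_\sigma$, but we do not use non-abelian Hodge theory. The main geometric step is to show that each $W_i$ cuts out an
\emph{irreducible} divisor on the general Hitchin fiber. We then pass from functions to differential operators by the order
filtration, as Frenkel and Teleman \cite{FT} did on the whole stack.

\bigskip

Our last result is the version for the moduli space $\M_X(n,\Lambda)$ of semi-stable vector bundles of rank $n \geq 2$ and
determinant $\Lambda$. Let $\Gamma'$ be the fundamental group of its very stable locus, $\TT'$ the identity component of
$\Hom(\Gamma',\CC^*)$, and $s'$ the number of irreducible wobbly divisors. Here $\Gv = \SL_n$.

\begin{theorem} \label{thm3}
Assume $g \geq 5$. The representations $\Phi(\sigma)|_{\Gamma'} \otimes t$ with $\sigma \in \Xx$ and $t \in \TT'$ form an
irreducible component of $\Hom(\Gamma',\GL_R)/\!/\GL_R$, of dimension
$$ 2(n^2-1)(g-1) + s' - 1. $$
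A general member is irreducible and is a smooth point of the character scheme.
\end{theorem}

All three theorems rely on the geometric Langlands correspondence. We make no claim about the other components of these
character varieties, and the bound $g \geq 5$ comes from a dimension count that we have not optimized. The last section makes
the statements explicit in rank two, using \cite{PP}.

\section{Proof of Theorem 1.1}

We first state the known results that we use. A theta characteristic of $X$ is fixed. It gives a square root of the canonical
bundle of $\Bun_G$ \cite[Section 4]{BD}, by which we identify half-twisted sheaves and $\Dd$-modules with ordinary ones.

\medskip

(A) \emph{The Hitchin map} \cite{Hi}, \cite{Fa}, \cite[Sections 1 and 2]{BD}. The stack $T^*\Mm$ is a local complete
intersection of pure dimension $2N$. The Hitchin map
$$ h : T^*\Mm \longrightarrow B = \bigoplus_k H^0(X,K^{d_k}) $$
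is flat and surjective, its components Poisson commute, and $\Nilp = h^{-1}(0)$ is Lagrangian. The semi-stable Higgs bundles
form an open substack. Its good moduli space $\Higgs$ is proper over $B$, and the general fiber is isomorphic to an abelian
variety of dimension $N$.

\medskip

(B) \emph{The correspondence} \cite{GR1}, \cite{GR5}. There is an equivalence $\LL$ from complexes of sheaves on $\Bun_G$ with
singular support in $\Nilp$ to $\mathrm{IndCoh}_{\Nilp}(\mathrm{LS})$, where $\mathrm{LS}$ is the stack of Betti $\Gv$-local
systems. It takes Hecke functors to tensor products with tautological bundles, and it is compatible with the de Rham version.
Over $\Xx^\circ$ the stack $\mathrm{LS}$ is smooth and the target category is that of quasi-coherent complexes.

For $\sigma \in \Xx^\circ$ the skyscraper at $\sigma$ corresponds to a Hecke eigensheaf, and any other eigensheaf for $\sigma$
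is a sum of shifts of it. By \cite[Theorem 6.1.3]{GR1}, which builds on \cite{FR}, this eigensheaf is perverse after a fixed
shift, has characteristic cycle $[\Nilp]$, and is a sum of simple objects indexed by the characters of the center of $\Gv$.
So there is exactly one summand on each connected component of $\Bun_G$. We denote by $\Ff_\sigma$ the one on $\Mm$. Then
$\Ff_\sigma = j_{!*}V_\sigma[N]$ with $V_\sigma$ irreducible of rank $R$, the $V_\sigma$ are pairwise non-isomorphic, and
\begin{equation} \label{ext}
\Ext^1(\Ff_\sigma,\Ff_\sigma) = H^1(X,\check{\fg}_\sigma) \quad \text{has dimension } 2N.
\end{equation}
Along a smooth divisor, the vanishing cycles of an intermediate extension with monodromy $T$ are the image of $T-1$. Hence
\begin{equation} \label{rank}
\rk(V_\sigma(\gamma_i)-1) = m_i .
\end{equation}

\medskip

(C) \emph{Opers} \cite[Sections 1, 3 and 5]{BD}. Let $\Dd$ be the sheaf of differential operators on the square root of the
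canonical bundle of $\Mm$. The order filtration satisfies $\gr \Dd = \Oo_{T^*\Mm}$. The ring $A = H^0(\Mm,\Dd)$ is a polynomial
ring with $\gr A = \Oo(B)$, and $\Dd$ is a flat right $A$-module. Closed points $\chi$ of $\mathrm{Spec}\,A$ are opers, and
their monodromy $\sigma(\chi)$ lies in $\Xx^\circ$. The module
$$ \Dd_\chi = \Dd \otimes_A \CC_\chi $$
is a Hecke eigensheaf for $\sigma(\chi)$ with characteristic cycle $[\Nilp]$. It has regular singularities by
\cite[Corollary 16.5.6]{AGKRRV}. By (B), it therefore corresponds to $\Ff_{\sigma(\chi)}$ under Riemann--Hilbert.

\medskip

(D) \emph{The character variety of $X$}. The schemes $\Hom(\pi_1(X),\Gv)$ and $\Xx$ are irreducible and normal \cite{Li},
\cite{HSS}. The complement of $\Xx^\circ$ has codimension at least $2$. Indeed, a semi-simple representation outside
$\Xx^\circ$ lands in the centralizer $H$ of a non-central semi-simple element. The character variety for $H$ has dimension
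$(2g-2)\dim H + 2\dim Z(H)$, and $\dim \Gv - \dim H \geq 2\max(1,\dim Z(H))$.

\bigskip

We say that $\chi$ is \emph{very general} if it avoids a suitable countable union of proper closed subsets of
$\mathrm{Spec}\,A$. The next lemma plays the role that generic vanishing \cite{S} plays on abelian varieties.

\begin{lemma} \label{generic}
Let $C$ be a bounded complex of $A$-modules with countably generated cohomology. For very general $\chi$ we have
$H^q(C \otimes^L_A \CC_\chi) = H^q(C) \otimes_A \CC_\chi$ for all $q$.
\end{lemma}

\begin{proof}
Each $H^q(C)$ is the union of a sequence of finitely generated modules. These are all free near a very general $\chi$, so
$\mathrm{Tor}^A_p(H^q(C),\CC_\chi) = 0$ for $p>0$.
\end{proof}

For a non-zero $u \in \fg$ let $\delta(u)$ be the dimension of its orbit. Let $\fl$ be the centralizer of its semi-simple part
and let $c(u)$ be the dimension of the center of $\fl$. Then
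\begin{equation} \label{delta}
\delta(u) \geq \dim \fg - \dim \fl \geq 2c(u).
\end{equation}
Moreover $\delta(u) \geq 2$, and $\delta(u) \geq 4$ unless $\fg = \mathfrak{sl}_2$.

\begin{lemma} \label{autom}
The locus of $(E,\phi) \in T^*\Mm$ with $H^0(X,\fg_E) \neq 0$ has codimension at least $2$. If $g \geq 3$, it has
codimension at least $3$.
\end{lemma}

\begin{proof}
Since $h^0(\fg_E \otimes K) = N + h^0(\fg_E)$, it suffices to show that the stack of pairs $(E,u)$ with
$0 \neq u \in H^0(X,\fg_E)$ has dimension at most $N-2$, respectively $N-3$.

Take the Jordan decomposition $u = u_s + u_n$ in the Lie algebra of $\mathrm{Aut}(E)$. The values of $u_s$ lie in one
conjugacy class. So $u_s$ amounts to a reduction of $E$ to a Levi subgroup $L$ together with a central element of $\fl$, and
$u_n$ is a nilpotent section of the bundle associated to $\fl$. Let $\fl = \bigoplus \fl_k$ be a Jacobson--Morozov grading for
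the generic value of $u_n$, and let $P \subset L$ be the parabolic subgroup with Lie algebra $\fp = \fl_{\geq 0}$. The section
$u_n$ determines a reduction to $P$ at the generic point of $X$, hence over $X$, and it lies in the subbundle $\fl_{\geq 2}$.
We use the same symbols for $P$-modules and their associated bundles.

The deformation complex of the pair formed by the $P$-bundle and $u_n$ is $\ad u_n : \fp \to \fl_{\geq 2}$. This map is
generically surjective, so $\HH^2 = 0$. Hence these pairs form a smooth stack of dimension
$$ \chi(\fl_{\geq 2}) - \chi(\fp) = (g-1)(\dim \fl_0 + \dim \fl_1) - \deg \fl_1 . $$
The map $\ad u_n$ embeds $\fl_{-1} = \fl_1^*$ into $\fl_1$, so $\deg \fl_1 \geq 0$. Also
$\dim \fl_0 + \dim \fl_1 = \dim \fg - \delta$, where $\delta$ and $c$ refer to the generic value of $u$. Adding the $c$
parameters of $u_s$ and using \eqref{delta}, we get dimension at most $N - (2g-3)\delta/2$. This gives both bounds.
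\end{proof}

Let $i : \Ss \hookrightarrow \Mm$ be the singular locus of the reduced divisor $\Ww$. It has codimension at least $2$.

\begin{proposition} \label{depth}
For very general $\chi$ the complex $i^!\Ff_{\sigma(\chi)}$ lies in perverse degrees $\geq 2$. In particular
$\Ext^1(Q,\Ff_{\sigma(\chi)}) = 0$ for every perverse sheaf $Q$ supported on $\Ss$.
\end{proposition}

\begin{proof}
Cover $\Mm$ by countably many smooth affine charts. On one of them let $Z$ be the preimage of $\Ss$ and let $D$ be the module
of sections of the pull-back of $\Dd$. Then $\gr D$ is the coordinate ring of a chart of $T^*\Mm$, which is Cohen--Macaulay
by (A). The preimage of $\Ss$ in $T^*\Mm$ has codimension at least $2$. Indeed, $T^*\Mm$ is a vector bundle over the locus where
$H^0(X,\fg_E)=0$, and Lemma \ref{autom} deals with the rest. So the local cohomology groups $H^q_Z(\gr D)$ vanish for
$q \leq 1$. The same then holds for each graded piece, for each step of the filtration, and for $D$.

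Since $D$ is flat over $A$, we have
$$ R\Gamma_Z(D \otimes_A \CC_\chi) = R\Gamma_Z(D) \otimes^L_A \CC_\chi . $$
The spaces $H^q_Z(D)$ have countable dimension. By Lemma \ref{generic}, the left-hand side lies in degrees $\geq 2$ for very
general $\chi$. Under Riemann--Hilbert the functor $R\Gamma_Z$ corresponds to $i_*i^!$, and we conclude by (C).
\end{proof}

\begin{proposition} \label{tangent}
For very general $\chi$ the Zariski tangent space of $\Ch^m(\Gamma)$ at $V_{\sigma(\chi)}$ has dimension at most $2N$.
\end{proposition}

\begin{proof}
Write $V$ and $\Ff$ for $V_{\sigma(\chi)}$ and $\Ff_{\sigma(\chi)}$. As $V$ is irreducible, a tangent vector is the class in
$\Ext^1(V,V)$ of a deformation $V'$ over $\CC[\epsilon]/(\epsilon^2)$ such that the minors of size $m_i+1$ of $V'(\gamma_i)-1$
vanish. By \eqref{rank}, row and column operations bring this matrix to the form $\mathrm{diag}(1_{m_i},\epsilon C)$, and the
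condition says that $C=0$. So $V'(\gamma_i)-1$ has rank $2m_i$ over $\CC$.

Put $\Ff' = j_{!*}V'[N]$. Intermediate extension preserves injections and surjections, so we have a complex
$$ \Ff \hookrightarrow \Ff' \twoheadrightarrow \Ff . $$
Let $Q$ be its middle cohomology. On $\Mm \setminus \Ss$ the characteristic cycle of $\Ff'$ is twice that of $\Ff$, by the
rank computation. Hence $Q$ is supported on $\Ss$. The kernel of $\Ff' \to \Ff$ is an extension of $Q$ by $\Ff$, and it splits
by Proposition \ref{depth}. So $Q$ is a subobject of the intermediate extension $\Ff'$, which forces $Q=0$.

Thus the class of $V'$ is in the image of $\Ext^1(\Ff,\Ff)$, and we apply \eqref{ext}.
\end{proof}

\begin{proposition} \label{finite}
The map $\sigma \mapsto V_\sigma$ extends to a finite morphism $\Phi : \Xx \to \Ch^m(\Gamma)$.
\end{proposition}

\begin{proof}
Let $\mathrm{Spec}\,O$ be a non-empty affine open subset of $\Hom(\pi_1(X),\Gv)$ lying over $\Xx^\circ$, and let $p$ be its map
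to $\mathrm{LS}$. Then $\LL^{-1}(p_*O)$ is a complex of sheaves of $O$-modules on $\Bun_G$, and it is a Hecke eigensheaf for the
universal local system. Let $\Ff_O$ be its restriction to $\Mm$, shifted so that its derived fibers at closed points are the
$\Ff_\sigma$.

On each chart, all sheaves with singular support in $\Nilp$ are locally constant along one fixed stratification
\cite[Chapter VIII]{KS}. Therefore the stalk at a point $y$ commutes with limits and colimits of such sheaves, and is
corepresented by a compact object. The image $P_y$ of this object under $\LL$ is coherent, hence perfect over $\Xx^\circ$. Up to
shift, the stalk of $\Ff_O$ at $y$ is $R\Hom(p^*P_y,O)$. So $\Ff_O$ is constructible with perfect stalks, and thus has perfect
costalks too.

It follows that $\Ff_O[-N]|_\Uu$ is a local system $V_O$ of projective $O$-modules of rank $R$. So the traces
$\mathrm{tr}\,V_\sigma(\gamma)$ are regular functions on $\Xx^\circ$, and by (D) they extend to $\Xx$. This defines $\Phi$,
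which lands in $\Ch^m(\Gamma)$ by \eqref{rank}.

Let $\KK$ be the fraction field of $O$. The conditions on stalks and costalks that characterize an intermediate extension
hold at the closed points of $\mathrm{Spec}\,O$, hence at the generic point. So $\Ff_\KK = j_{!*}V_\KK[N]$, and $V_\KK$ is
absolutely irreducible.

To prove finiteness, let $\fo$ be a discrete valuation ring with fraction field $\KK$ that contains $\CC$ and all traces of
$V_\KK$. We have to show that it contains $\Oo(\Xx)$. By \cite{V}, the ring $\Oo(\Xx)$ is integral over the subring generated by
the traces of the local systems $\tau \circ \sigma$, where $\tau$ runs through the irreducible representations of $\Gv$. So it
suffices to show that each $\tau \circ \sigma_\KK$ preserves an $\fo$-lattice.

The image of $\fo[\Gamma]$ in $\End V_\KK$ is a finitely generated $\fo$-module, because it spans $\End V_\KK$ and the trace form
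is non-degenerate. So $V_\KK$ contains an invariant lattice. Its intermediate extension is a constructible complex of
$\fo$-modules $\Ff_\fo$ with $\Ff_\fo \otimes \KK = \Ff_\KK$. Apply the Hecke functor of $\tau$ to $\Ff_\fo$, and restrict to
$\{E\} \times X$, where $E$ is a very stable bundle in the component of $\Bun_G$ to which $\tau$ moves $\Mm$. We get a
constructible complex of $\fo$-modules on $X$. By the Hecke property, its tensor product with $\KK$ is a shift of
$(\tau \circ \sigma_\KK)^{\oplus R}$. Its cohomology sheaves are locally constant on a dense Zariski open subset of $X$, whose
fundamental group surjects onto $\pi_1(X)$. This gives the required lattice.
\end{proof}

We can now finish the proof. The image of $\Phi$ is closed and irreducible of dimension $2N$. By Proposition \ref{tangent} it
contains a point where the tangent space of $\Ch^m(\Gamma)$ has dimension at most $2N$. So $\Ch^m(\Gamma)$ is smooth at that
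point and $\Phi(\Xx)$ is the component through it. Finally $\Phi$ is finite and injective on $\Xx^\circ$, hence birational onto
its image, and $\Xx$ is normal. \qed

\section{Proof of Theorem 1.2}

In this section $g \geq 5$. Let $M \subset \Mm$ be the open locus of stable bundles $E$ without non-trivial automorphisms such
that $H^0(X,\fg_E(x)) = 0$ for all $x \in X$. It is a smooth variety. By Serre duality, $\fg_E \otimes K$ is globally generated
for $E \in M$. We put $Y = T^*M$.

\begin{lemma} \label{codim}
The complements of $M$ in $\Mm$, of $Y$ in $T^*\Mm$, and of $Y$ in $\Higgs$ have codimension at least $3$.
\end{lemma}

\begin{proof}
A non-stable bundle has a reduction to a proper parabolic subgroup $P$ with $\deg \fp \geq 0$, and such reductions form a stack
of dimension at most $(g-1)\dim P$. A stable bundle with a non-trivial automorphism reduces to a proper reductive subgroup $H$,
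and $\dim \Bun_H = (g-1)\dim H$. So both loci have codimension at least $g-1$.

Now fix $x \in X$ and consider a smooth irreducible family of pairs $(E,u)$, with $E$ stable and
$0 \neq u \in H^0(X,\fg_E(x))$. Take a general member, and let $\delta$ and $c$ refer to the generic value of $u$. The Lie algebra
$\fg$ is a finite union of Jordan classes, which are invariant under scaling, and the class of this value has dimension
$\delta + c$. Near the generic point of $X$, the nearby members of the family take values in the same class.

Let $I \subset \fg_E(x)$ be the saturation of the image of $\ad u$. It has rank $\delta$. A tangent vector to the family is given
by a \v{C}ech cocycle $\xi_{ab}$ of $\fg_E$ and local sections $\dot{u}_a$ of $\fg_E(x)$ with
$\dot{u}_a - \dot{u}_b = [\xi_{ab},u]$. The $\dot{u}_a$ glue to a section of $\fg_E(x)/I$. Let $J/I$ be the subsheaf generated
by all these sections. Its rank $c'$ is at most $c$, because the $\dot{u}_a$ are tangent to the Jordan class. As $J/I$ is
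globally generated, $h^1(J/I) \leq gc'$. As $\fg_E(x)$ is semi-stable of slope $1$, Riemann--Roch gives
$h^1(J) \geq (g-2)(\delta+c')$.

The class of $\xi_{ab}$ lies in the kernel of $\ad u : H^1(X,\fg_E) \to H^1(X,J)$. The image of this map is that of $H^1(X,I)$,
so by \eqref{delta} its rank is
$$ h^1(J) - h^1(J/I) \geq (g-2)\delta - 2c' \geq (g-3)\delta \geq 4 . $$
Thus the stable bundles with $H^0(X,\fg_E(x)) \neq 0$ have codimension at least $4$. Letting $x$ vary, we obtain the first claim.

The second claim follows from the first and Lemma \ref{autom}. It implies the third on the locus of stable Higgs bundles, where
automorphism groups are finite. The remaining points of $\Higgs$ come from proper Levi subgroups $L$. They form families of
dimension at most $(2g-2)\dim L + 2\dim Z(L) \leq 2N - 2(2g-3)$.
\end{proof}

In particular $U = M \cap \Uu$ has fundamental group $\Gamma$.

\begin{lemma} \label{critical}
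Let $Z \subset M$ be a smooth locally closed subvariety of codimension $k \in \{1,2\}$. The critical locus of
$h : T^*M|_Z \to B$ has codimension at least $3-k$.
\end{lemma}

\begin{proof}
We fix $E \in Z$ and estimate the codimension in the fiber $H^0(X,\fg_E \otimes K)$. The non-regular elements of $\fg$ have
codimension $3$ and $\fg_E \otimes K$ is globally generated. So the Higgs fields that are non-regular at some point of $X$ have
codimension at least $2$, and we may assume that $\phi$ is everywhere regular. Then
$\ker \ad \phi = \bigoplus_l K^{1-d_l}$ by Kostant's theorem. The map sending $a \in B^*$ to the Hamiltonian vector $v_a$ of
$a \circ h$ at $(E,\phi)$ is the edge map
$$ B^* = H^1(X,\ker \ad \phi) \longrightarrow \HH^1(X,\fg_E \to \fg_E \otimes K), $$
which is injective.

Suppose that $(E,\phi)$ is critical. Then $d(a \circ h)$ is conormal to $T^*M|_Z$ for some $a \neq 0$. This means that $v_a$ is a
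vertical vector $\psi \neq 0$ lying in the conormal space of $Z$ at $E$. Since the components of $h$ Poisson commute,
$dh(\psi) = 0$. The quadratic component of this equation is $\kappa(\phi,\psi) = 0$, where $\kappa$ is the Killing form.

For fixed $\psi \neq 0$ with zero divisor $\Delta$, the map $\kappa(\cdot,\psi) : \fg_E \otimes K \to K^2(-\Delta)$ is surjective.
Semi-stability of $\fg_E$ gives $\deg \Delta \leq 2g-2$, so the target has positive degree. It is generated by the image of
$H^0(X,\fg_E \otimes K)$, which therefore has dimension at least $2$. So $\kappa(\phi,\psi)=0$ imposes at least two conditions
on $\phi$, while $\psi$ varies in a projective space of dimension $k-1$.
\end{proof}

Let $D \subset Y$ be the preimage of $\Ww$. Let $Z \subset D$ be the union of the preimage of $\Ss$ and the critical locus of $h$
on the smooth part of $D$. By Lemma \ref{critical}, the closed set $Z$ has codimension at least $2$ in $Y$, and
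\begin{equation} \label{dominant}
\text{every component of $Z$ of codimension $2$ in $Y$ dominates $B$.}
\end{equation}
The divisor $D \setminus Z$ is a disjoint union of irreducible varieties $D_1,\ldots,D_s$, each smooth over $B$.

\begin{lemma} \label{irreducible}
The general fiber of $D_i \to B$ is irreducible. Every regular function on $D_i$ that is locally constant along the fibers comes
from $\Oo(B)$.
\end{lemma}

\begin{proof}
Let $\tilde{D}_i$ be the normalization of the closure of $D_i$ in $\Higgs$, and let $\tilde{D}_i \to B' \to B$ be the Stein
factorization. Given a prime divisor $\Delta \subset B'$, choose a prime divisor $\tilde{\Delta} \subset \tilde{D}_i$ dominating
it. The image of $\tilde{\Delta}$ in $\Higgs$ has codimension $2$ and does not dominate $B$. By Lemma \ref{codim} and
\eqref{dominant}, it lies neither in $\Higgs \setminus Y$ nor in the closure of $Z$. Hence $\tilde{\Delta}$ meets $D_i$.

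Since $D_i$ is smooth over $B$, the map $B' \to B$ is \'etale at the generic point of $\Delta$. By purity of the branch locus it
is \'etale everywhere, so $B' = B$. This proves the first assertion. A function as in the second assertion is then a rational
function on $B$. It has no poles, because the image of $D_i$ contains the generic point of every $\Delta$.
\end{proof}

Choose homogeneous linear coordinates $a_1,\ldots,a_N$ on $B$. Let $\Kk$ be the Koszul complex of the commuting derivations
$\{a_l,\cdot\}$ of $\Oo_Y$, placed in degrees $0,\ldots,N$. Its differential is $\Oo(B)$-linear. Where $h$ is smooth these
derivations form a basis of the relative tangent bundle, so there $\Kk = \Omega^\bullet_{Y/B}$.

\begin{proposition} \label{classical}
We have $\HH^0(T^*U,\Kk) = \Oo(B)$, and $\HH^1(T^*U,\Kk)$ is a finitely generated $\Oo(B)$-module of rank at most $2N+s-1$.
\end{proposition}

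\begin{proof}
For $E$ very stable the map $T^*_EM \to B$ is finite and surjective. So $T^*U \to B$ is faithfully flat with connected general
fiber, which gives the first claim.

The stack of semi-stable Higgs bundles is Cohen--Macaulay. By Lemma \ref{codim} we get $H^q(Y,\Oo) = H^q(\Higgs,\Oo)$ for
$q \leq 1$, and these modules are finitely generated by properness. Hence $\HH^1(Y,\Kk)$ is finitely generated.

Next we remove $Z$. Since $H^q_Z(Y,\Oo) = 0$ for $q \leq 1$, we have $\HH^1_Z(Y,\Kk) = 0$, and $\HH^2_Z(Y,\Kk)$ consists of the
elements of $H^2_Z(Y,\Oo)$ killed by all the derivations. An element of $H^2_Z(Y,\Oo)$ is determined by its germs at the generic
points of the components of $Z$ of codimension $2$. By \eqref{dominant}, at such a point one of the derivations is transversal to
$Z$. It raises the order of the pole along $Z$ by exactly one, so it is injective on these germs. Thus $\HH^2_Z(Y,\Kk) = 0$ and
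$\HH^1(Y \setminus Z,\Kk) = \HH^1(Y,\Kk)$.

The $D_i$ are smooth over $B$, and so is $Y$ near them. Since $T^*U = Y \setminus D$, the relative Gysin sequence reads
$$ \HH^1(Y \setminus Z,\Kk) \to \HH^1(T^*U,\Kk) \to \bigoplus_{i=1}^s \HH^0(D_i,\Omega^\bullet_{D_i/B})
\to \HH^2(Y \setminus Z,\Kk). $$
The third term is $\Oo(B)^s$ by Lemma \ref{irreducible}, so the second is finitely generated. The general fiber of
$Y \setminus Z$ is an abelian variety minus a subset of codimension at least $2$. So the first term has rank $2N$. The last map
sends the $i$-th generator to the class of a non-zero effective divisor on this abelian variety. It therefore has rank at least
one, and the bound follows.
\end{proof}

\begin{proposition} \label{quantum}
For very general $\chi$ and $V = V_{\sigma(\chi)}$ we have
$$ \dim H^0(\Gamma,\End V) \leq 1, \qquad \dim H^1(\Gamma,\End V) \leq 2N+s-1 . $$
\end{proposition}

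\begin{proof}
Lift $a_l$ to an operator $\hat{a}_l \in A$, of order $e_l$ say. Let $\Cc$ be the Koszul complex of the commuting operators
$[\hat{a}_l,\cdot]$ on $\Dd|_U$. It is a complex of flat right $A$-modules. Filter it by order, shifting the filtration on the
summand indexed by $I \subset \{1,\ldots,N\}$ by $\sum_{l \in I}(e_l-1)$. The filtration is exhaustive and bounded below, and
$\gr \Cc$ is the direct image of $\Kk|_{T^*U}$.

For the induced filtration, $\gr \HH^q(U,\Cc)$ is a subquotient of the $\Oo(B)$-module $\HH^q(T^*U,\Kk)$. For $q \leq 1$ it is
finitely generated by Proposition \ref{classical}. Hence $\HH^q(U,\Cc)$ is a finitely generated $A$-module with a good filtration,
and it has the same rank as its associated graded module. This rank is at most $1$ for $q=0$ and at most $2N+s-1$ for $q=1$.

The module $\Dd_\chi$ is resolved by the Koszul complex of right multiplication by the $\hat{a}_l - \chi(\hat{a}_l)$ on $\Dd$.
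Left multiplication by $\hat{a}_l - \chi(\hat{a}_l)$ on $\Dd_\chi$ is induced by $[\hat{a}_l,\cdot]$. Therefore
$$ R\Hom_{\Dd|_U}(\Dd_\chi,\Dd_\chi) = R\Gamma(U,\Cc) \otimes^L_A \CC_\chi . $$
As $\Dd_\chi$ has regular singularities, the left-hand side computes $H^\bullet(U,\End V)$, which agrees with group cohomology in
degrees $0$ and $1$. The cohomology of $R\Gamma(U,\Cc)$ has countable dimension, so Lemma \ref{generic} finishes the proof.
\end{proof}

\begin{lemma} \label{eigenvalue}
We have $m_i < R$. Hence $1$ is an eigenvalue of $\Phi(\sigma)(\gamma_i)$ for all $\sigma \in \Xx$.
\end{lemma}

\begin{proof}
Work on a small affine open subset of $M \setminus \Ss$ that meets $W_i$ and on which $W_i$ has an equation $f$. The graded
module of $\Dd/f\Dd$ is the ring of functions on $T^*M|_{W_i}$, which dominates $B$. So $A \to \Dd/f\Dd$ is injective. By Lemma
\ref{generic} applied to the cokernel, it stays injective after tensoring with a very general $\CC_\chi$. Thus $f$ is not
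surjective on $\Dd_\chi$. But if $m_i = R$, then $\Ff_{\sigma(\chi)} = Rj_*V_{\sigma(\chi)}[N]$ along this part of $W_i$, and $f$
acts invertibly on the corresponding $\Dd$-module.
\end{proof}

We now combine these results. By \cite{AB} we have $H^1(\Mm,\CC) = 0$ and $H^2(\Mm,\CC) = \CC$. The Gysin sequence
$$ 0 \to H^1(\Gamma,\CC) \to \CC^s \to \CC $$
shows that $\dim \TT \geq s-1$ and that $t \mapsto (t(\gamma_i))_i$ is a finite morphism $\TT \to (\CC^*)^s$.

By Lemma \ref{eigenvalue}, $t(\gamma_i)^{\pm 1}$ is a root of the characteristic polynomial of $\gamma_i^{\pm 1}$ in
$\Phi(\sigma) \otimes t$. So $\Oo(\TT)$ is integral over the image of $\Oo(\Ch(\Gamma))$ in $\Oo(\Xx \times \TT)$. Then so are the
traces of $\Phi(\sigma)$, and so is $\Oo(\Xx)$ by Proposition \ref{finite}. Hence $\Xx \times \TT \to \Ch(\Gamma)$ is finite.

Its image has dimension at least $2N+s-1$. By Proposition \ref{quantum}, it contains a point where the tangent space of
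$\Ch(\Gamma)$ has at most this dimension. So the image is a generically reduced component and $\dim \TT = s-1$. By generic
smoothness and $\TT$-equivariance, the differential at $(\sigma,1)$ is bijective for general $\sigma$. It maps the tangent space
of $\TT$ onto the first summand of
$$ H^1(\Gamma,\End V_\sigma) = H^1(\Gamma,\CC) \oplus H^1(\Gamma,\End_0 V_\sigma), $$
which gives the last assertion. \qed

\section{Proof of Theorem 1.3}

Take $G = \PGL_n$, and let $\Mm$ be the component of degree $\deg \Lambda$ modulo $n$. Let $\Mm'$ be the stack of vector bundles
of rank $n$ and determinant $\Lambda$, with the scalar automorphisms divided out. It is a connected \'etale Galois cover of $\Mm$,
whose group is the $n$-torsion of the Jacobian. Its stable part is the stable part of $\M_X(n,\Lambda)$. So $\Gamma'$ is a normal
subgroup of $\Gamma$ containing all $n$-th powers.

Let $M'$ be the preimage of $M$. Lemmas \ref{codim} and \ref{critical} pass to this finite \'etale cover, as do the sheaf $\Dd$
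and the operators $\hat{a}_l$. Beyond these, the proofs of Lemma \ref{irreducible} and of Propositions \ref{classical} and
\ref{quantum} use only the properties (A) and the regularity of $\Dd_\chi$. The properties (A) hold for $\Mm'$, the general
Hitchin fiber being a connected Prym variety \cite{Hi}. So for very general $\chi$ the restriction $V'$ of $V_{\sigma(\chi)}$ to
$\Gamma'$ satisfies
$$ \dim H^0(\Gamma',\End V') \leq 1, \qquad \dim H^1(\Gamma',\End V') \leq 2N+s'-1 . $$
Since $V'$ is semi-simple by Clifford's theorem, it is irreducible.

We again have $H^1(\Mm',\CC) = 0$ and $H^2(\Mm',\CC) = \CC$ by \cite{AB}. So $\dim \TT' \geq s'-1$, and evaluation on the
meridians is a finite morphism on $\TT'$. These meridians are conjugates of the $\gamma_i$, so Lemma \ref{eigenvalue} applies to
them. As before, $\Oo(\TT')$ and the traces of $\Phi(\sigma)|_{\Gamma'}$ are integral over the traces of
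$\Phi(\sigma)|_{\Gamma'} \otimes t$. The same holds for all traces of $\Phi(\sigma)$, because $\gamma^n \in \Gamma'$ for every
$\gamma \in \Gamma$. By Proposition \ref{finite}, the map from $\Xx \times \TT'$ to the character scheme of $\Gamma'$ is finite.
Comparing dimensions at $V'$ completes the proof. \qed

\section{Examples}

We take $G = \PGL_2$ and $\lambda = \deg \Lambda \in \{0,1\}$. Then $\Xx$ is the $\SL_2$-character variety, of dimension $6g-6$,
and $R = 2^{3g-3}$. By \cite[Theorem 1.1]{PP} the wobbly divisor of $\M_X(2,\Lambda)$ is the union of the divisors $\Ww_k$ with
$\lceil (g-\lambda)/2 \rceil \leq k \leq g-\lambda$. A general bundle in $\Ww_k$ carries a nilpotent Higgs field with
$2g-2k-\lambda$ zeros. The corresponding component of the nilpotent cone has multiplicity $2^{2g-2k-\lambda}$ by \cite{HH}. So for
$g \geq 3$ the conditions of Theorem \ref{thm1} on the monodromy $T_k$ around $\Ww_k$ are
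$$ \rk(T_k - 1) \leq 2^{2g-2k-\lambda}. $$

\subsection{Genus $3$, $\lambda = 0$}
The representations have rank $64$. On the stack of $\PGL_2$-bundles the $64$ components of $\Ww_3$ become a single divisor, so
$s=2$. The two conditions are $\rk(T_2-1) \leq 4$ and $\rk(T_3-1) \leq 1$. They define a variety with a component of dimension
$12$ whose normalization is $\Xx$.

\subsection{Genus $g \geq 5$, $\lambda = 1$}
All the $\Ww_k$ are irreducible, so $s' = \lceil g/2 \rceil$. By Theorem \ref{thm3}, the twists of the local systems of Hecke
eigensheaves are dense in a component of dimension $6g-7+\lceil g/2 \rceil$ of the rank $2^{3g-3}$ character variety of the very
stable locus of $\M_X(2,\Lambda)$.

\subsection{Genus $g \geq 5$, $\lambda = 0$}
The divisor $\Ww_g$ has $2^{2g}$ components, and the monodromy of $V_\sigma$ around each of them is a pseudo-reflection. We find
$s' = \lfloor g/2 \rfloor + 2^{2g}$, and the component has dimension $6g-7+\lfloor g/2 \rfloor + 2^{2g}$.

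\end{document}
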